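# Normal forms and classification of supercritical skew-product maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study analytic skew-product maps with factors in $\mathrm{SL}(2,\mathbb R)$ over Diophantine circle rotations. Every nonuniformly hyperbolic map of this type is shown to be measurably conjugate to $\mathrm{diag}(a,1/a)$, where $a$ is a trigonometric polynomial with only real zeros. This polynomial governs the scaling limits of the map. Every integrable conjugacy between two such maps is analytic. When the zeros of $a$ are nonresonant, which is the typical case, we give a complete set of invariants for analytic conjugacy and prove that all values of the invariants occur. No symmetry is assumed, and the Lyapunov exponent need not be large.

## 1. Introduction and main results

This paper is about the products
$$A^{*n}(x)=A(x+(n-1)\alpha)\cdots A(x+\alpha)A(x),\qquad A^{*-n}(x)=A^{*n}(x-n\alpha)^{-1},\tag{1.1}$$
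which describe the iterates of the skew-product map $G=(\alpha,A):(x,\eta)\mapsto(x+\alpha,A(x)\eta)$. The factor $A:\mathbb T\to\mathrm{SL}(2,\mathbb R)$ is real analytic on $\mathbb T=\mathbb R/\mathbb Z$. The same notation is used for scalar factors. Throughout, $\alpha$ is Diophantine: for some $\gamma>0$ and $\tau\ge1$, we have $\|k\alpha\|\ge\gamma|k|^{-\tau}$ for all integers $k\neq0$. Define
$$L(y)=\lim_{n\to\infty}\frac1n\int_{\mathbb T}\log\|A^{*n}(x+iy)\|\,dx,\qquad L=L(0).\tag{1.2}$$
We call $G$ *supercritical* if $L>0$ and $G$ is not uniformly hyperbolic. In this case, Avila's global theory [14] provides $h_0>0$ and an integer $\omega\ge1$, the acceleration, such that
$$L(y)=L+2\pi\omega|y|,\qquad |y|\le h_0.\tag{1.3}$$
Moreover, $(\alpha,A(\cdot+iy))$ is uniformly hyperbolic for $0<|y|\le h_0$, and its invariant directions are holomorphic in $x+iy$.

Uniformly hyperbolic maps are analytically conjugate to constants, and so are many maps with $L=0$ [4,10]. A supercritical map never is. A hint at what replaces the constants comes from the almost Mathieu family. Ketoja and Satija [5] observed that its localized phase is controlled by a single strong coupling fixed point; see also [7]. Koch [16] proved that rescaled Fibonacci iterates converge to scalar entire functions times a constant matrix of rank one. His theorem concerns the golden mean, periodic rotation numbers, and reversible maps near the almost Mathieu family at large coupling. His limits are generated by the scalar factor $4\sin\pi(x-\rho)\sin\pi(x+\rho)$.

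We will see that such a scalar factor is an exact normal form for every supercritical map. A sequence is called *moderate* if it is $O(n^K)$ for some $K$, and *negligible* if it is $O(n^{-K})$ for all $K$. Let $S_h=\{x\in\mathbb C/\mathbb Z:|\mathrm{Im}\,x|<h\}$.

**Definition 1.1.** A *sine polynomial* is a function
$$a(x)=e^{L}\prod_{j=1}^{2\omega}2\sin\pi(x-c_j),\qquad L>0,\quad\omega\ge1,\quad c_j\in\mathbb R.\tag{1.4}$$
Set $\Omega_n=\{c_j+k\alpha:1\le j\le 2\omega,\ |k|\le n\}\subset\mathbb T$, $\Omega=\bigcup_n\Omega_n$, and $d_n(x)=\mathrm{dist}(x,\Omega_n)$. Denote by $\mathcal W_a$ the set of functions $\phi$ on $S_h\setminus\mathbb T$, for some $h>0$, that are limits of meromorphic functions $\phi_n$ on $S_h$ satisfying
$$\phi_0=0,\qquad|\phi_n-\phi_{n-1}|\le\varepsilon_n\,d_n^{-m},\tag{1.5}$$
with $m$ a fixed integer and $\varepsilon_n$ negligible. We say that $a$ is a *multiplier* of $G$, with *frame* $M$, if
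$$M(x+\alpha)^{-1}A(x)M(x)=\begin{bmatrix}a(x)&0\\0&1/a(x)\end{bmatrix},\qquad\det M=1,\qquad M(\bar x)=\overline{M(x)},\tag{1.6}$$
and if $M$ or $e^{\pi ix}M$ has entries in $\mathcal W_a$.

A function in $\mathcal W_a$ has boundary values almost everywhere on $\mathbb T$, and they are the same from both sides. So a frame is in particular a measurable conjugacy on the circle.

Replacing $c_j$ by $c_j+\alpha$ yields another multiplier, with frame $M\,\mathrm{diag}(\sigma,1/\sigma)$, where $\sigma(x)=\sin\pi(x-c_j-\alpha)$. Sine polynomials that are related by finitely many such moves, or their inverses, are called *equivalent*.

**Theorem 1.2.** *Every supercritical map has a multiplier, with a $1$-periodic frame. The numbers $L$ and $\omega$ in (1.4) are its Lyapunov exponent and its acceleration.*

The Oseledets theorem only gives a diagonal form with measurable entries. Here the entries depend on $2\omega+1$ real numbers. A first consequence is that scaling is universal in the entire supercritical regime. Let $q_n$ be the continued fraction denominators of $\alpha$.

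**Theorem 1.3.** *Let $a$ and $M$ be as in Theorem 1.2. Assume that $1/d_n(x_0)$ is moderate, which holds for almost every $x_0\in\mathbb T$. Define*
$$F_n(\xi)=\frac{a^{*q_n}(x_0+\xi/q_n)}{a^{*q_n}(x_0+i/q_n)},\qquad P=M(x_0)\begin{bmatrix}1&0\\0&0\end{bmatrix}M(x_0)^{-1}.$$
*Then, uniformly on compact subsets of $\mathbb C$,*
$$\frac{A^{*q_n}(x_0+\xi/q_n)}{a^{*q_n}(x_0+i/q_n)}-F_n(\xi)P\longrightarrow0.\tag{1.7}$$
*The sequence $F_n$ is locally bounded. Its accumulation points are nonzero entire functions with real zeros, and two accumulation points with the same zeros are equal.*

A *conjugacy* from $G$ to $G'=(\alpha,A')$ is a measurable function $B:\mathbb R\to\mathrm{SL}(2,\mathbb R)$, with $B(x+1)=B(x)$ or $B(x+1)=-B(x)$, that satisfies $B(x+\alpha)A(x)=A'(x)B(x)$ almost everywhere.

**Theorem 1.4.** *Every conjugacy between two supercritical maps that is integrable on $[0,1]$ agrees almost everywhere with a real analytic one.*

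**Definition 1.5.** A sine polynomial $a$ is *nonresonant* if for some $K$ and all $i,j$, we have $\|c_i-c_j-k\alpha\|\ge|k|^{-K}$ whenever $|k|$ is large. It is *reduced* if distinct zeros in $\mathbb T$ lie on distinct orbits. A map is nonresonant if it has a nonresonant multiplier.

For reduced $a$, let $\mathcal T_a$ be the set of families $t=(t_c)$, indexed by the zeros $c\in\mathbb T$ of $a$. Here $t_c$ is a real polynomial in $x-c$ with nonzero constant term, whose degree is less than the multiplicity of $c$.

Every sine polynomial is equivalent to a reduced one. If the zeros are simple, then $\mathcal T_a=(\mathbb R\setminus\{0\})^{2\omega}$. In the nonresonant case, functions in $\mathcal W_a$ have formal Laurent series at the points of $\Omega$, so that we can speak of their poles.

**Theorem 1.6.** *Let $a$ be a reduced nonresonant sine polynomial.*

*(a) If $G$ has multiplier $a$ and a frame with columns $u,s$, then there is a unique $t\in\mathcal T_a$ such that $s-t_cu/a$ has no pole at $c$, for each zero $c$ of $a$. The assignment $G\mapsto t$ induces a bijection*
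$$\{\text{maps with multiplier }a\}/\text{analytic conjugacy}\;\longrightarrow\;\mathcal T_a/\mathbb R_+.$$

*(b) For such a map, $\Omega$ is the set of all $x\in\mathbb T$ for which some orbit $n\mapsto A^{*n}(x)\eta$ with $\eta\ne0$ is bounded on $\mathbb Z$.*

*(c) Nonresonant multipliers of analytically conjugate maps are equivalent.*

So a nonresonant map is determined, up to analytic conjugacy, by its Lyapunov exponent, $2\omega$ orbits of the rotation, $2\omega-1$ norming constants, and signs. These data can be prescribed freely, subject to nonresonance. The norming constants are invisible to measurable conjugacy. In fact, if the zeros of $a$ are simple, then any two maps with multiplier $a$ have a conjugacy that belongs to $L^p$ for all $p<1$. Thus the exponent $1$ in Theorem 1.4 is optimal.

**Theorem 1.7.** *(a) For every real analytic $A$ and almost every $\alpha$, the map $(\alpha,A)$ is nonresonant if it is supercritical.*

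*(b) Fix a Diophantine $\alpha$ and a nonconstant real analytic potential $V$. For all $E$ outside a set of Hausdorff dimension zero, the map with factor $\left[\begin{smallmatrix}E-V&-1\\1&0\end{smallmatrix}\right]$ is nonresonant if it is supercritical.*

Points where the stable and unstable directions meet were constructed at large coupling by Young [6] and by Wang and Zhang [15]. The zeros of Dirichlet determinants were studied by Goldstein and Schlag [12], and Han and Schlag [17] showed that the acceleration counts them.

The closest work is that of Ge and Jitomirskaya [18]. For Schrödinger factors and all but a zero-dimensional set of supercritical energies, they find the $2\omega$ orbits that carry eigenfunctions, and they reduce the center of the Aubry dual to a constant. So Theorem 1.6(b) has a counterpart in [18], as does our matching of points across scales in Proposition 3.3. Theorem 1.7(b) is deduced from their result, which is not used elsewhere. To our knowledge, the normal form, the rigidity theorem and the classification are new.

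The main idea is as follows. Since $\det A=1$, the zero sets of the matrix elements of $A^{*n}$ satisfy a discrete wave equation, up to negligible displacements. So they are generated by translating a single divisor. This divisor may have negative coefficients, but zero sets do not. This forces it to be cohomologous to a positive divisor, which is the divisor of $a$.

Section 2 contains the basic estimates, and Theorem 1.2 is proved in Section 3. Scaling and rigidity are treated in Section 4, the classification in Section 5, and Theorem 1.7 in Section 6.

**Remarks.**

∘ Theorems 1.2–1.4 include the resonant maps. We do not classify those, and we do not claim that their multipliers are unique up to equivalence.

∘ The elements of $\mathcal W_a$ are monogenic functions in the spirit of Borel; see [13] for their role in small divisor problems. Prescribing poles through triangular matrices, as in Section 5, is an idea from soliton theory and from discrete Riemann–Hilbert problems [9].

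## 2. Matrix elements and their zeros

**Convention 1.** We write $T\phi=\phi(\cdot+\alpha)$ and $z=e^{2\pi ix}$. All strips have $h<1/4$. Statements about sequences are meant for large $n$. The constants $C$ and the negligible sequences $\varepsilon_n$ may change from line to line.

The set $\mathcal W_a$ is an algebra. It is invariant under $T^{\pm1}$, and it contains $1/a$ and all analytic functions on $\mathbb T$. From (1.5) we get
$$|\phi_n|\le Cd_n^{-m},\qquad|\phi|\le C|\mathrm{Im}\,x|^{-m},\qquad|\phi-\phi_n|\le\varepsilon_n|\mathrm{Im}\,x|^{-m}.\tag{2.1}$$
For real $x$ we also have
$$|\phi(x+iy)|\le\Phi(x):=\sum_n\varepsilon_nd_n(x)^{-m}.\tag{2.2}$$
If $m\ge1$ and $p<1/m$, then $\int\Phi^p\le C\sum_n n\varepsilon_n^p<\infty$. Wherever $\Phi(x)$ is finite, $\phi_n$ converges uniformly on the vertical segment through $x$. This gives the boundary values mentioned earlier.

**Lemma 2.1.** *(a) Let $X,Y\subset\mathbb C/\mathbb Z$ be finite, with $|X||Y|\le K$. Among any $K+1$ consecutive integers there is a $k$ with $\mathrm{dist}(X,Y-k\alpha)\ge\frac\gamma2K^{-\tau}$.*

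*(b) Let $F$ be holomorphic on the disk $|x-x_0|\le r$, with $x_0$ real. If $|F|\le\varepsilon|\mathrm{Im}\,x|^{-m}$ on the boundary, then $|F|\le\varepsilon(3/r)^m$ for $|x-x_0|\le r/2$.*

*(c) For a sine polynomial $a$, both $|a^{*n}|$ and $1/|a^{*-n}|$ are at least $e^{nL/2}d_n^{2\omega}$.*

**Proof.** (a) Each pair in $X\times Y$ rules out at most one $k$.

(b) Multiply $F$ by $((x-x_0)^2-r^2)^m$, whose modulus on the boundary is $(2r|\mathrm{Im}\,x|)^m$, and use the maximum principle.

(c) Fix $j$. For all but one of $n$ consecutive values of $k$, we have
$$|2\sin\pi(x+k\alpha-c_j)|\ge|2\sin\pi(\mathrm{Re}\,x+k\alpha-c_j)|\ge\gamma n^{-\tau}.$$
The remaining factor is at least $d_n(x)$. The function $\log\max(|2\sin\pi x|,\gamma n^{-\tau})$ has nonnegative mean and variation $O(\log n)$. The discrepancy of the orbit decays like a power of $n$. So by Koksma's inequality [2], the product over $k$ is at least $e^{-o(n)}d_n(x)$. **QED**

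Let now $G$ be supercritical. For unit vectors $v,w\in\mathbb R^2$, define
$$f_n=w^\top A^{*n}v,\qquad\lambda_n=f_{n+1}/Tf_n.$$
The following lemma is in the spirit of [8,12,17].

**Lemma 2.2.** *For almost every $(v,w)$, and for all small $h$ outside a countable set, there is $h'<h$ such that the following holds.*

*(a) $f_n$ has no zeros in the collar $h'\le|\mathrm{Im}\,x|\le h$. Its winding numbers along $\mathrm{Im}\,x=\pm h$ are $\mp\omega n+\mathrm{const}$. On the collar, $\lambda_n$ converges uniformly to a function $\lambda$, and $\log|\lambda|$ has mean $L(y)$ on the line $\mathrm{Im}\,x=y$.*

*(b) $|f_n|\ge e^{nL/2}$ at all points of $S_h$ whose distance from the zeros of $f_n$ is at least $\rho_n=\exp(-n^{1/(10\tau)})$.*

**Proof.** (a) On $S_{h_0}\setminus\mathbb T$, choose holomorphic vector fields $u_0$ and $s_0$ that span the unstable and stable directions, with $\det(u_0,s_0)=1$. Then $Au_0=\ell\,Tu_0$, where $\log|\ell|$ has mean $L(y)$. By (1.3), $\ell$ has winding number $\mp\omega$ for $\pm y>0$. Locally uniformly in $y\ne0$,
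$$f_n=\ell^{*n}\big[(w^\top T^nu_0)\det(v,s_0)+o(1)\big].$$
Apart from finitely many directions $v$ and $w$, the functions $w^\top u_0$ and $\det(v,s_0)$ have isolated zeros. Any collar that avoids these zeros satisfies (a), with $\lambda=\ell\det(v,s_0)/T\det(v,s_0)$. By unique ergodicity, we also have $|f_n|\ge e^{nL}$ on $\partial S_h$.

(b) Let $\psi_n=\log\|A^{*n}\|$, and let $X_n$ be the integral of $\psi_n-\log|f_n|\ge0$ over $S_{h_0}$. For fixed $x$, the value $f_n(x)$ is a trigonometric polynomial of degree one in each of the angles of $v$ and $w$, with supremum at least $\|A^{*n}(x)\|/2$. So the fourth moment of $\psi_n(x)-\log|f_n(x)|$ with respect to $(v,w)$ is bounded by an absolute constant. Hence $\sum n^{-2}X_n^4<\infty$ almost surely, and we may assume that $X_n\le n^{1/2}$.

Let $x\in S_{h_0/4}$ and $n^{-1/8}\le r\le h_0/8$. Pick a smooth function $0\le\chi\le1$ that equals $1$ on the disk of radius $r$ about $x$, vanishes outside the disk of radius $2r$, and satisfies $|\Delta\chi|\le Cr^{-2}$. For some $J\asymp r^{-1/\tau}$, the functions $T^k\chi$ with $0\le k<J$ have disjoint supports.

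Since $\psi_n$ is subharmonic and $0\le\psi_n\le Cn$, the measure $\Delta\psi_n$ has mass $O(n)$ in $S_{h_0/2}$. Furthermore, $|T^k\psi_n-\psi_n|\le Ck$. Averaging over $k$ gives $\int\psi_n\Delta\chi\le Cn/J+CJ$. So the number $\nu(r)$ of zeros of $f_n$ within distance $r$ of $x$ satisfies
$$\nu(r)\le C\big(n/J+J+r^{-2}X_n\big)\le Cnr^{1/\tau}.\tag{2.3}$$
In particular, $f_n$ has $O(n)$ zeros in $S_{h_0/4}$.

Let $\mathcal G_h\ge0$ be the Green's function of $S_h$. By the Poisson–Jensen formula,
$$\log|f_n(x)|\ge nL-\sum_\zeta\mathcal G_h(x,\zeta),$$
where $\zeta$ ranges over the zeros in $S_h$. We have $\mathcal G_h(x,\zeta)\le C-\log|x-\zeta|$, uniformly in $h$. If no zero is closer to $x$ than $\rho_n$, then by (2.3), the zeros within distance $r$ contribute at most
$$Cnr^{1/\tau}\log(1/r)+Cn^{1-1/(8\tau)}\log(1/\rho_n).$$
Fix $r$ so that this is less than $nL/4$ for large $n$. The other zeros contribute less than $nL/4$ if $h$ is small, since $\mathcal G_h\to0$ uniformly on $|x-\zeta|\ge r$ as $h\to0$. **QED**

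## 3. Divisors and the multiplier

Fix $h'<h$ as in Lemma 2.2. A divisor is a finite integer combination of points $[x]$ with $|\mathrm{Im}\,x|\le h'$. Its size $|D|$ is the sum of the absolute values of its coefficients. We set $T[x]=[x-\alpha]$.

**Convention 2.** In this section, all sequences of divisors have moderate size. Sequences of functions are meromorphic on $S_h$ and have such divisors. A function is *normalized* if its winding number along the upper collar is zero.

We write $D_n\sim D_n'$ if the difference is a sum of moderately many *dipoles* $[x]-[x']$ of uniformly negligible length $|x-x'|$. We write $\phi_n\simeq\psi_n$ if on every smaller strip, $\phi_n/\psi_n-1$ is negligible outside a union of moderately many disks of negligible radius.

The components of such a union have negligible diameter. This has the following consequences.

1. By the argument principle, $\phi_n\simeq\psi_n$ implies $\mathrm{div}\,\phi_n\sim\mathrm{div}\,\psi_n$. By the maximum principle, components that contain no zero or pole of $\phi_n/\psi_n$ can be discarded.
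2. If $\mathrm{div}\,\phi_n\sim D_n$, then there is $\psi_n\simeq\phi_n$ with divisor $D_n$ and the same upper winding number. It is obtained by multiplying $\phi_n$ by one factor $(z-z')/(z-z'')$ for each dipole.
3. Moderately many translates of a relation $\simeq$ can be multiplied together. If $\phi_{n+1}\simeq\phi_n$, then $\phi_N\simeq\phi_n$ uniformly for $n\le N\le n^K$, for any fixed $K$.

Two points are *linked* if they differ by a moderate integer multiple of $\alpha$ plus a negligible amount. If $x_n$ and $x_n'$ are linked, then $[x_n]-[x_n']\sim(1-T)H_n$ for some $H_n$.

**Lemma 3.1.** *Let $E_n,E_n',Z_n$ denote nonnegative divisors.*

*(a) Suppose that $Y_n+\sum_{k=0}^{N-1}T^kD_n\sim Z_n$, where $N=N_n>|Y_n|$ is moderate. Then $D_n\sim E_n+(1-T)H_n$ for some $E_n$ and $H_n$.*

*(b) If $E_n-E_n'\sim(1-T)H_n$, then the points of $E_n$ and $E_n'$ can be matched in linked pairs.*

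*(c) Suppose that $E_n+D_n+D_n'\sim Z_n$, and that the supports of $D_n$ and $D_n'$ are at least $n^{-C}$ apart. Then $E_n+D_n\sim E_n'$ for some $E_n'$.*

**Proof.** Consider the set of all points that occur in the given relation, including the endpoints of its dipoles. Its cardinality is moderate.

For (a) and (b), join two points if they form one of the dipoles or differ by $\alpha$. Any two points in the same component $\Gamma$ are linked. In case (a), summing coefficients over $\Gamma$ gives
$$Y_n(\Gamma)+ND_n(\Gamma)=Z_n(\Gamma)\ge0.$$
Since $N>|Y_n|$, the integer $D_n(\Gamma)$ is nonnegative. Choose a point $x_\Gamma$ in each component and set $E_n=\sum_\Gamma D_n(\Gamma)[x_\Gamma]$. In case (b), the same summation gives $E_n(\Gamma)=E_n'(\Gamma)$.

For (c), join only the endpoints of dipoles, and call the components *clusters*. A cluster has negligible diameter, so it meets at most one of the two supports. In either case, its mass under $E_n+D_n$ is nonnegative. Move this mass to a single point of the cluster. **QED**

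**Lemma 3.2.** *(a) If $\phi_n$ is normalized and $\mathrm{div}\,\phi_n\sim(1-T)H_n$, then $\phi_n\simeq\mu_n\,g_n/Tg_n$, with $g_n$ normalized and $\mu_n$ constant.*

*(b) If $g_n$ is normalized and $g_n/Tg_n\simeq\mu_n$ with $\mu_n$ constant, then $\mu_n-1$ is negligible, and $g_n\simeq\kappa_n$ for some constants $\kappa_n$.*

**Proof.** (a) The function $\Pi_n=\prod_\zeta(z-e^{2\pi i\zeta})^{H_n(\zeta)}$ is normalized. By property 2, we have $\phi_n\simeq e^{\chi_n}\Pi_n/T\Pi_n$ with $\chi_n$ holomorphic on $S_h$. Since $\alpha$ is Diophantine, $\chi_n=\mathrm{const}+\chi_n'-T\chi_n'$ with $\chi_n'$ holomorphic on $S_h$. Take $g_n=\Pi_ne^{\chi_n'}$.

(b) Let $D_n=\mathrm{div}\,g_n$. Then $D_n-T^kD_n\sim0$ for any moderate $k$. Choose $k$ by Lemma 2.1(a) so that the two supports are separated. By Lemma 3.1(c), both $D_n$ and $-D_n$ are equivalent to nonnegative divisors. Since $\sim$ preserves degrees, $D_n\sim0$.

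Thus $g_n\simeq e^{\chi_n}$ with $\chi_n$ holomorphic on $S_h$. By property 1, $\chi_n-T\chi_n$ differs negligibly from a logarithm of $\mu_n$, on all of any smaller strip. This function has mean zero, so the logarithm is negligible. Dividing Fourier coefficients by $1-e^{2\pi ik\alpha}$ shows that $\chi_n$ differs negligibly from its mean on any smaller strip. **QED**

**Proposition 3.3.** *There is a function $a=\mu z^{-\omega}\prod_{j=1}^{2\omega}(z-e^{2\pi ic_j})$, with $c_j$ real and $|\mu|=e^L$, such that*
$$f_n=a^{*n}\,g_n\,T^ne_n,\qquad g_{n+1}\simeq g_n,\qquad e_{n+1}\simeq e_n.\tag{3.1}$$
*For each $j$, all but $o(N)$ of the points $c_j-k\alpha$ with $0\le k<N$ are at negligible distance from a zero of $f_N$.*

**Proof.** For $X\in\mathrm{SL}(2,\mathbb C)$ and any vectors $v,v',w,w'$,
$$(w^\top Xv)(w'^\top Xv')-(w^\top Xv')(w'^\top Xv)=\det(w,w')\det(v,v').\tag{3.2}$$
Take $X=TA^{*(n-1)}$, $v'=Av$, and $w'=(T^nA)^\top w$. This shows that $f_{n+1}Tf_{n-1}-f_nTf_n$ is bounded. By Lemma 2.2(b),
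$$\lambda_n\simeq\lambda_{n-1}.\tag{3.3}$$
Iterating the identity $f_{k+1}=\lambda_kTf_k$, we obtain for $N=n^2$
$$f_{n+N}\simeq T^Nf_n\prod_{k=0}^{N-1}T^k\lambda_n.$$
The left side has no poles, and $f_n$ has $O(n)$ zeros. So Lemma 3.1(a) gives
$$\mathrm{div}\,\lambda_n\sim E_n+(1-T)H_n,\qquad E_n\ge0.$$
By Lemma 2.2(a), $E_n$ consists of $2\omega$ points $c_{j,n}$.

By (3.3) and Lemma 3.1(b), these points can be labeled in such a way that $c_{j,n+1}-c_{j,n}-k_{j,n}\alpha$ is negligible, with moderate integers $k_{j,n}$. So $c_{j,n}-\alpha\sum_{l<n}k_{j,l}$ converges, with negligible error, to a point $c_j$. This point is linked to $c_{j,n}$. After changing $H_n$, we may assume that $E_n=\sum_j[c_j]$.

Let $b=z^{-\omega}\prod_j(z-e^{2\pi ic_j})$. Then $\lambda_n/b$ is normalized, and Lemma 3.2(a) gives $\lambda_n\simeq\mu_nb\,g_n/Tg_n$. By (3.3), Lemma 3.2(b) applies to $g_{n+1}/g_n$. So $\mu_n$ converges with negligible error to some $\mu\ne0$, and after multiplying each $g_n$ by a constant, we have $g_{n+1}\simeq g_n$. With $a=\mu b$,
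$$\lambda_n\simeq a\,g_n/Tg_n.\tag{3.4}$$
Define $e_n$ by the first equation in (3.1). Then $f_{n+1}=\lambda_nTf_n\simeq a^{*(n+1)}g_nT^{n+1}e_n$, which shows that $e_{n+1}\simeq e_n$.

Next, choose $K$ with $|\mathrm{div}\,g_n|+|\mathrm{div}\,e_n|\le n^{K-1}$, and let $n=\lceil N^{1/K}\rceil$. Then $f_N\simeq a^{*N}g_nT^Ne_n$, so $\mathrm{div}\,f_N\sim\mathrm{div}\,a^{*N}+D$ with $|D|=o(N)$. For fixed $j$, the points $c_j-k\alpha$ lie in distinct clusters. Each of these clusters contains a zero of $f_N$, unless it meets the support of $D$. This proves the last claim.

By Lemma 2.2(a), applied also with a smaller $h$, only $O(1)$ zeros of $f_N$ in $S_h$ lie outside any given neighborhood of $\mathbb T$. So each $c_j$ is real. Finally, averaging the logarithm of the modulus of (3.4) over a line in the collar gives $|\mu|=e^L$. **QED**

**Proof of Theorem 1.2.** Choose bases $v_1,v_2$ and $w_1,w_2$ of $\mathbb R^2$ such that Lemma 2.2 holds for all four functions $f_n^{ij}=w_i^\top A^{*n}v_j$, with a common collar. Apply Proposition 3.3 to $f_n^{11}$, and set
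$$g_n^j=g_nf_n^{1j}/f_n^{11},\qquad e_n^i=e_n\,T^{-n}(f_n^{i1}/f_n^{11}).$$
By (3.2) and Lemma 2.2(b),
$$f_n^{11}f_n^{22}\simeq f_n^{12}f_n^{21},\qquad f_n^{11}f_{n+1}^{12}\simeq f_n^{12}f_{n+1}^{11},\qquad f_{n+1}^{21}\,Tf_n^{11}\simeq f_{n+1}^{11}\,Tf_n^{21}.$$
Therefore $g^j_{n+1}\simeq g^j_n$ and $e^i_{n+1}\simeq e^i_n$, and for every moderate $N\ge n$,
$$f_N^{ij}\simeq a^{*N}\,g_n^j\,T^Ne_n^i.\tag{3.5}$$

We first move all poles onto $\Omega$. By Lemma 2.1(a), there is a moderate $N\ge n$ for which the divisors of $g_n^j$ and $T^Ne_n^i$ are at least $n^{-C}$ apart. Apply Lemma 3.1(c) and property 2 to (3.5). This allows us to replace $g_n^j$ and $e_n^i$, within their $\simeq$ classes, by functions for which $a^{*N}g_n^j$ and $a^{*N}T^Ne_n^i$ are holomorphic. This property persists if $N$ is increased. So we may take $N=N_n=n^K$, with $K$ a fixed integer.

Next we prove convergence. Let $\phi_n$ be one of these four sequences. Fix $h''\in(h',h)$, and define
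$$W_n(x)=\prod_{j=1}^{2\omega}\mathrm{dist}\big(x,\{c_j+k\alpha:|k|\le N_n\}\big),\qquad K_n=\sup_{S_{h''}}W_n|\phi_n|<\infty.$$
Since $W_{n+1}\le W_n$ and $\phi_{n+1}\simeq\phi_n$, we have
$$W_{n+1}|\phi_{n+1}-\phi_n|\le\varepsilon_nK_n\tag{3.6}$$
outside certain components $U$ of negligible diameter. By property 1, these components lie inside $S_{h''}$.

The points of each orbit segment are at least $n^{-C}$ apart. So on $U$, each factor of $W_{n+1}$ either equals $|x-p|$ for a single point $p$, or varies by at most a factor $2$. Thus $W_{n+1}$ is comparable on $U$ to the modulus of a polynomial that cancels the poles of $\phi_{n+1}-\phi_n$. By the maximum principle, (3.6) holds on all of $S_{h''}$, up to a factor that depends only on $\omega$.

It follows that $K_{n+1}\le(1+C\varepsilon_n)K_n$, so $K_n$ is bounded. Since $W_n\ge d_{N_n}^{2\omega}$, we obtain (1.5) after reindexing. Hence $g_n^j$ and $e_n^i$ converge to functions $g^j$ and $e^i$ in $\mathcal W_a$. On the part of the collar inside $S_{h''}$, the convergence is uniform and the limits are bounded away from zero.

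Define a vector $u$ and a row vector $s^*$ by $w_i^\top u=e^i$ and $s^*v_j=g^j$. By (3.5) with $N=n$, we have on this part of the collar
$$A^{*n}=a^{*n}\big[(T^nu)s^*+o(1)\big].$$
Substitute this into the identities $A^{*(n+1)}=(T^nA)A^{*n}=(TA^{*n})A$ and $A^{*2n}=(T^nA^{*n})A^{*n}$. The result is
$$Au=a\,Tu,\qquad(Ts^*)A=a\,s^*,\qquad s^*u=1.$$
These equations extend analytically to $S_{h''}\setminus\mathbb T$. Define $s$ by $s^*=\det(\cdot,s)$. Then $M=(u,s)$ satisfies the first two conditions in (1.6).

It remains to make $M$ real. Write $a=e^{i\theta}a_0$ with $a_0$ a sine polynomial. The vector field $\tilde u(x)=\overline{u(\bar x)}$ also spans the unstable direction. So $\tilde u=\beta u$, where $\beta=s^*\tilde u$ belongs to $\mathcal W_a$ and satisfies $T\beta=e^{2i\theta}\beta$. On each half-strip, this forces $\beta=\kappa_\pm z^k$. The boundary values agree and have modulus $1$, so $\kappa_+=\kappa_-$ has modulus $1$.

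The frame $(\beta^{1/2}u,\beta^{-1/2}s)$ is real, and its multiplier is the sine polynomial $\pm a_0$. If $k$ is odd, then moving one zero by $\alpha$ makes the frame $1$-periodic. **QED**

## 4. Scaling limits and rigidity

Let $M=(u,s)$ be a frame, with approximants $M_n=(u_n,s_n)$ as in (1.5). The rows of $M^{-1}$ are $s^*=\det(\cdot,s)$ and $u^*=\det(u,\cdot)$. Define $s_n^*$ and $u_n^*$ analogously. By (1.6),
$$A^{*n}=a^{*n}\,(T^nu)s^*+\frac1{a^{*n}}\,(T^ns)u^*,\qquad n\in\mathbb Z.\tag{4.1}$$

**Proof of Theorem 1.3.** Write $q=q_n$. On the line $\mathrm{Im}\,x=y$ with $\pm y>0$, the function $a'/a$ has mean $\mp2\pi i\omega$ and variation $O(1/|y|)$. By the Denjoy–Koksma inequality [3],
$$F_n'(\xi)/F_n(\xi)=\mp2\pi i\omega+O(1/|\mathrm{Im}\,\xi|),\qquad\pm\mathrm{Im}\,\xi>0,$$
uniformly in $n$. Moreover, $F_n(i)=1$, and $|F_n(\xi)|$ is an increasing function of $|\mathrm{Im}\,\xi|$. So $F_n$ is locally bounded, and its accumulation points are nonzero with real zeros.

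If two accumulation points have the same zeros, then the difference of their logarithmic derivatives is entire and $O(1/|\mathrm{Im}\,\xi|)$. It vanishes by Lemma 2.1(b), so the two functions agree.

Fix $R>0$, and let $l=\lfloor q^\delta\rfloor$ with $\delta>0$ small. By the assumption on $x_0$, the approximant $M_l$ is holomorphic and $O(l^C)$ on a disk of radius $l^{-C}$ about $x_0$. Also $M_l(x_0)\to M(x_0)$ and $\|q\alpha\|<1/q$. So by Cauchy's estimate, $(T^qu_l)s_l^*=P+o(1)$ on the disk $|x-x_0|\le R/q$.

The function $A^{*q}-a^{*q}(T^qu_l)s_l^*$ is holomorphic on this disk. By (4.1), (2.1) and Lemma 2.1(c), its norm is at most
$$\big(\varepsilon_l|a^{*q}|+Ce^{-qL/2}\big)\,|\mathrm{Im}\,x|^{-2m-2\omega}.$$
Divide by $|a^{*q}(x_0+i/q)|\ge1$ and apply Lemma 2.1(b). This proves (1.7) for $|\xi|\le R/2$. **QED**

**Proof of Theorem 1.4.** Let $a,M$ and $a',M'$ be given by Theorem 1.2 for the two maps, and let $B$ be the conjugacy. Under $T$, the off-diagonal entries of $M'^{-1}BM$ are multiplied by $(aa')^{\pm1}$. Since $\log|aa'|$ has positive mean, they vanish by the ergodic theorem and recurrence. So almost everywhere,
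$$B=M'\,\mathrm{diag}(b,1/b)\,M^{-1},\qquad Tb/b=a'/a.\tag{4.2}$$
We have $|b|^{\pm1}\le\|B\|\|M\|\|M'\|$. By (2.2), $\log|b|$ is integrable.

Let $g$ be an outer function [1] in the disk $|z|<1$ with boundary modulus $|b|$. The functions $Tg/g$ and $z^{\omega'}a'/(z^\omega a)$ are both outer, and they have the same boundary modulus. So they agree up to a constant $\mu$ of modulus $1$. Hence $\beta=g/b$ is a unimodular function on $\mathbb R/2\mathbb Z$ that satisfies $T\beta=\mu z^{\omega'-\omega}\beta$.

If $\omega'\ne\omega$, then the Fourier coefficients of $\beta$ have constant modulus along arithmetic progressions, which is impossible. So $\beta$ is an eigenfunction of $T$, and $b=\kappa e^{\pi ikx}g$ for some constant $\kappa$ and integer $k$.

Now (4.2) shows that $B$ is the boundary value of a holomorphic function $\tilde B$ on a strip $0<\mathrm{Im}\,x\le h$. By (2.2) and the Poisson representation of $\log|g|$, the functions $\log\|\tilde B(\cdot+iy)\|$ are uniformly integrable. So the subharmonic function $\log\|\tilde B\|$ is bounded by the Poisson integral of its boundary values on the strip. By Jensen's inequality, the same holds for $\|\tilde B\|$.

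Since $B$ is integrable, it follows that $\tilde B(\cdot+iy)\to B$ in $L^1$. Since $B$ is real, reflection and Morera's theorem extend $\tilde B$ holomorphically across the real axis. **QED**

The next lemma locates the bounded orbits. It does not assume nonresonance.

**Lemma 4.1.** *Let $a$ be a multiplier of $G$ and $x_0\in\mathbb T$. If $n\mapsto A^{*n}(x_0)\eta$ is bounded on $\mathbb Z$ for some $\eta\ne0$, then $d_n(x_0)$ is negligible.*

**Proof.** Suppose that $d_n(x_0)\ge2n^{-K}$ for infinitely many $n$. For these $n$, let $k=\lfloor n/2\rfloor$ and consider the disk $|x-x_0|\le n^{-K}$. On this disk, $T^lM_k$ is holomorphic and moderate for $l=0,\pm k$. By Lemma 2.1(c), $a^{*k}$ and $1/a^{*-k}$ are exponentially large there. The functions
$$T^l\det M_k-1,\qquad A^{*k}/a^{*k}-(T^ku_k)s_k^*,\qquad a^{*-k}A^{*-k}-(T^{-k}s_k)u_k^*$$
are holomorphic on the disk. By (4.1) and (2.1), they are bounded by $\varepsilon_n|\mathrm{Im}\,x|^{-2m}$. So they are negligible at $x_0$, by Lemma 2.1(b).

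The first estimate shows that $T^ku_k$ and $T^{-k}s_k$ have norm at least $n^{-C}$ at $x_0$. The other two then show that $s_k^*\eta$ and $u_k^*\eta$ are negligible at $x_0$. Since $(\det M_k)\eta=(s_k^*\eta)u_k+(u_k^*\eta)s_k$, we conclude that $\eta=0$. **QED**

## 5. Norming constants and classification

**Convention 3.** In this section, $a$ is reduced and nonresonant. We fix $r_n=\delta n^{-K}$, with $\delta$ small, such that distinct points of $\Omega_n$ are at least $4r_n$ apart.

If $d_n(x)$ is negligible, then the point of $\Omega_n$ nearest to $x$ is eventually independent of $n$. Thus
$$d_n(x)\text{ negligible}\quad\Longrightarrow\quad x\in\Omega.\tag{5.1}$$

**Lemma 5.1.** *Let $\phi\in\mathcal W_a$.*

*(a) At each $p\in\Omega$, the Laurent coefficients of $\phi_n$ converge. The resulting formal series depends only on $\phi$, and it is compatible with sums, products and $T$.*

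*(b) For $p\in\Omega_n\setminus\Omega_{n-1}$, each coefficient of this series is moderate in $n$, and the coefficients of its principal part are negligible.*

*(c) If all these series have poles of order at most $m'$, then (1.5) can be achieved with $m=m'$. If there are no poles, then $\phi$ is analytic across $\mathbb T$.*

**Proof.** Apply Cauchy's estimate to $\phi_n-\phi_{n-1}$ on the circle $|x-p|=r_n$. This shows that each coefficient converges with negligible error, uniformly in $p\in\Omega_n$. It also gives (b), since $\phi_{n-1}$ is holomorphic at points outside $\Omega_{n-1}$.

If $\phi=0$, then (2.1) and Lemma 2.1(b), applied to $(x-p)^m\phi_n$, show that all coefficients tend to zero. So the series does not depend on the approximants. The rest of (a) follows by passing to the limit.

For (c), subtract from $\phi_n$, for each $p\in\Omega_n$, a polynomial in $\cot\pi(x-p)$ that lowers the order of the pole to $m'$. Its coefficients can be taken negligible. The new differences $\phi_n-\phi_{n-1}$ are negligible outside the disks $|x-p|<r_n$. Inside these disks, apply the maximum principle to $(x-p)^{m'}(\phi_n-\phi_{n-1})$. If $m'=0$, then the new approximants are holomorphic and converge uniformly. **QED**

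We call $\phi$ *regular* at $p$ if its series has no pole there. In this case, $\phi(p)$ denotes the constant term.

**Lemma 5.2.** *Let $(u,s)$ be a frame and $c$ a zero of $a$. Then $u$ is regular and nonzero at $c-k\alpha$ for $k\ge0$, and $s$ is regular and nonzero at $c+k\alpha$ for $k\ge1$.*

**Proof.** We have $Au=a\,Tu$, and $a(c-k\alpha)\ne0$ for $k\ge1$. So $u$ has the same order $\nu$ at all points $p=c-k\alpha$. Its leading coefficients $\eta_k$ satisfy $A^{*k}(p)\eta_k=a^{*k}(p)\eta_0$.

If $\nu>0$, then the constant term of $\det(u,s)$ at $p$ involves only the principal part of $s$. So it is negligible in $k$, by Lemma 5.1(b). This contradicts $\det(u,s)=1$.

If $\nu<0$, then $\eta_k$ is negligible. The function $A^{*k}/a^{*k}$ is holomorphic on the disk $|x-p|\le r_k$. By (4.1) and Lemma 2.1(c), it is $O(|\mathrm{Im}\,x|^{-2m})$ on the boundary. So it is moderate at $p$, which forces $\eta_0=0$, a contradiction.

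The argument for $s$ is the same, with $A^{*-k}$ in place of $A^{*k}$. **QED**

At a zero $c$, the series $u$ and $as=A^{-1}Ts$ are thus regular and nonzero, and $\det(u,as)=a$. So $as\equiv t_cu$ modulo $a$, for a unique $t\in\mathcal T_a$. Equivalently, $MQ_c^{-1}$ is regular at $c$, where
$$Q_c=\begin{bmatrix}1&t_c/a\\0&1\end{bmatrix}.\tag{5.2}$$

**Proposition 5.3.** *Every $t\in\mathcal T_a$ arises in this way from a supercritical map with multiplier $a$.*

**Proof.** For each zero $c$, define germs $\theta_p$ at the points $p$ on the orbit of $c$. Start with $\theta_c=t_c/a$ and $T\theta_{c+\alpha}=1/(at_c)$, and for $k\ge1$ set
$$\theta_{c-k\alpha}=\frac{T^k\theta_c}{(a^{*k})^2},\qquad T^k\theta_{c+(k+1)\alpha}=\frac{\theta_{c+\alpha}}{(a^{*k})^2}.$$
For $p=c+k\alpha$, define $Q_p=\left[\begin{smallmatrix}1&\theta_p\\0&1\end{smallmatrix}\right]$ if $k\le0$, and $Q_p=\left[\begin{smallmatrix}1&0\\\theta_p&1\end{smallmatrix}\right]$ if $k\ge1$. Let $\Lambda=\mathrm{diag}(a,1/a)$. A direct computation gives
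$$(TQ_{c+\alpha})\Lambda Q_c^{-1}=\begin{bmatrix}a&-t_c\\1/t_c&0\end{bmatrix},\qquad(TQ_{p+\alpha})\Lambda Q_p^{-1}=\Lambda\quad\text{if }a(p)\ne0.\tag{5.3}$$
In both cases the right side is regular.

Call $M$ *adapted* at $p$ if $MQ_p^{-1}$ is regular at $p$. Suppose that we have a real matrix function $M$ with entries in $\mathcal W_a$ and determinant $1$ that is adapted at every point of $\Omega$. By (5.3) and Lemma 5.1(c), the factor $A=(TM)\Lambda M^{-1}$ is real analytic. Its Lyapunov exponents are given by (1.3), so it is supercritical. It remains to construct $M$.

Let $m$ be the largest multiplicity of a zero of $a$. Each $\theta_p$ has a pole of order at most $m$. Let $\hat\theta_p$ be the polynomial in $\cot\pi(x-p)$, without constant term, that has the same principal part. By Lemma 2.1(c), its coefficients are exponentially small in $|k|$ for $p=c+k\alpha$.

We add one pole at a time. For a vector $\eta$, let $\mathcal N(\eta)$ be the nilpotent matrix $\eta\det(\eta,\cdot)$. Suppose that $\det M=1$ and that $M$ is regular at $p$. Then $MQ_pM^{-1}=\mathbf 1\pm\theta_p\mathcal N(\eta)$, where $\eta$ is a column of $M$. Let $\hat\eta$ be the polynomial in $\sin2\pi(x-p)$ of degree less than $2m$ that agrees with $\eta$ modulo $(x-p)^{2m}$. With the same sign, define
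$$R=\mathbf 1\pm\hat\theta_p\,\mathcal N(\hat\eta).$$
Then $\det R=1$, and $R$ is holomorphic away from $p$. It is real if $M$ is real. Both $\mathcal N(\hat\eta)-\mathcal N(\eta)$ and $\mathcal N(\hat\eta)\mathcal N(\eta)$ vanish to order $2m$ at $p$. So $R\,(\mathbf 1\mp\theta_p\mathcal N(\eta))$ is regular, which means that $RM$ is adapted at $p$. At all other points, regularity and adaptedness are preserved.

Enumerate $\Omega$ as $p_1,p_2,\ldots$, in order of increasing $|k|$. Then $p_n\in\Omega_n$, and $|\hat\theta_{p_n}|\le Ce^{-n/C}$ outside the disk $|x-p_n|<r_n$. Fix a large $n_0$ and set $M_{n_0}=\mathbf 1$. For $n>n_0$, let $M_n=R_nM_{n-1}$ be the result of the above step at $p_n$.

On a fixed strip, define $K_n=\sup d_n^m\|M_n\|$. By Cauchy's estimate, the polynomial $\hat\eta$ used at $p_n$ is $O(n^CK_{n-1})$. Therefore
$$d_n^m\|M_n-M_{n-1}\|\le Cn^Ce^{-n/C}K_{n-1}^3\tag{5.4}$$
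outside the disks of radius $r_n$ about the points of $\Omega_n$. The poles of $M_n$ and $M_{n-1}$ have order at most $m$, by adaptedness. So the maximum principle extends (5.4) into these disks.

The constant $C$ does not depend on $n_0$. If $n_0$ is large, then $K_n\le2$ for all $n$, by induction. So $M_n$ converges to a matrix with entries in $\mathcal W_a$. The limit is adapted at $p_n$ for $n>n_0$ and regular at $p_1,\ldots,p_{n_0}$. Performing the above step at these remaining points completes the construction. **QED**

**Proof of Theorem 1.6.** (a) Existence and uniqueness of $t$ were shown above. Two frames for the same $G$ and $a$ differ by a factor $\mathrm{diag}(b,1/b)$ with $Tb=b$. So $b$ is constant on each half-strip. The two constants have to agree and be real, by the boundary values. Changing the frame multiplies $t$ by $b^{-2}$. If $B$ is an analytic conjugacy, then $BM$ is a frame with the same $t$. So the assignment is well defined, and it is onto by Proposition 5.3.

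To prove that it is one-to-one, suppose that $G$ and $G'$ have frames $M$ and $M'$ with the same $t$. Then
$$B=M'M^{-1}=(M'Q_c^{-1})(MQ_c^{-1})^{-1}$$
is regular at each zero $c$. Since $(TB)A=A'B$, it is regular on all of $\Omega$. By Lemma 5.1(c), $B$ is analytic.

(b) By Lemma 4.1 and (5.1), bounded orbits occur only over $\Omega$. Conversely, let $c$ be a zero of $a$ and $\eta=u(c)$. Then $t_c(c)A(c)\eta=s(c+\alpha)$, and
$$A^{*-k}(c)\eta=\frac{u(c-k\alpha)}{a^{*k}(c-k\alpha)},\qquad A^{*k}(c+\alpha)s(c+\alpha)=\frac{s(c+(k+1)\alpha)}{a^{*k}(c+\alpha)}.$$
The numerators are moderate. The denominators grow exponentially, by Lemma 2.1(c) and the minimum principle on disks of radius $r_{k}$. So the orbit of $\eta$ decays in both directions.

(c) We may assume that $a$ and $a'$ are reduced nonresonant multipliers of the same map. By (b), their zeros lie on the same orbits. After moving zeros, we may assume that $a$ and $a'$ vanish at the same points.

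Their frames are related by $u=bu'$ and $s=s'/b$, where $a\,Tb=a'b$. By Lemma 5.2, $b$ is regular and nonzero at both $c$ and $c+\alpha$, for each zero $c$. So $a$ and $a'$ have the same multiplicity at $c$. They also have the same $L$, and thus $a'=\pm a$. The equation $Tb=-b$ has no nonzero $2$-periodic solution, so $a'=a$. **QED**

We can now justify the claim that Theorem 1.4 is optimal. Assume that the zeros of $a$ are simple, and consider two maps whose norming constants $t$ and $t'$ are not proportional. By (5.2), the conjugacy $M'M^{-1}$ has at most simple poles. By Lemma 5.1(c) and (2.2), it belongs to $L^p$ for all $p<1$. But by Theorem 1.6, the two maps are not analytically conjugate.

## 6. Typical maps

The proof of part (a) of Theorem 1.7 follows the idea of Bourgain and Goldstein [8] of eliminating frequencies by semialgebraic estimates.

**Proof of Theorem 1.7.** (a) Fix $A$ and unit vectors $v,w$. Define $\tilde f_N(\alpha,x)$ like $f_N$, but with the Fourier series of $A$ truncated at order $N^2$. This is a Laurent polynomial in $e^{2\pi i\alpha}$ and $z$, of degree at most $N^4$ in each variable. Let $\Sigma_N\subset\mathbb T^2$ consist of all pairs $(\alpha,\mathrm{Re}(\zeta-\zeta'))$, where $\tilde f_N(\alpha,\cdot)$ vanishes at $\zeta$ and $\zeta'$, but not identically.

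In trigonometric coordinates, $\Sigma_N$ is semialgebraic. It has finite fibers over $\alpha$, and its description involves a fixed number of variables. By quantifier elimination and cylindrical decomposition [11], $\Sigma_N$ is covered by at most $N^{C_0}$ graphs of monotone functions $\beta:I\to[0,1]$. Here $C_0$ is an absolute constant, and $I$ is an interval or a point.

Let $H=N^{C_0+2}$. Denote by $\mathcal E_N$ the set of all $\alpha$ such that
$$\|\beta-l\alpha\|\le H^{-2}\quad\text{for some }(\alpha,\beta)\in\Sigma_N\text{ and some integer }l\text{ with }2H\le|l|\le8H.$$
Consider one of the graphs. By the weak-type maximal inequality for the measure $|d\beta|$, the function $\beta$ is $H$-Lipschitz after removing a set of measure $O(1/H)$. On the remaining set, $\alpha\mapsto l\alpha-\beta(\alpha)$ expands distances by at least $|l|/2$, and its range lies in an interval of length $O(|l|)$. So each $l$ contributes a measure $O(H^{-2})$. In total, $\mathcal E_N$ has measure $O(N^{C_0}/H)=O(N^{-2})$.

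By the Borel–Cantelli lemma and Fubini's theorem, almost every $\alpha$ is Diophantine and belongs to only finitely many $\mathcal E_N$, for almost every $(v,w)$. Fix such an $\alpha$, and assume that $(\alpha,A)$ is supercritical. Use such a pair as $(v_1,w_1)$ in the proof of Theorem 1.2.

Given a large $|k|$, choose $N$ with $3H\le|k|\le7H$. On $S_h$ we have $|f_N-\tilde f_N|\le1$. By Proposition 3.3, Lemma 2.2(b) and Rouché's theorem, there are integers $0\le k_j<N$ such that $c_j-k_j\alpha$ is at negligible distance from a zero of $\tilde f_N$. Now use that $\alpha\notin\mathcal E_N$, with $l=k-k_i+k_j$. This gives
$$\|c_i-c_j-k\alpha\|\ge\tfrac12H^{-2}\ge k^{-2}.$$
So the multiplier is nonresonant.

(b) We use the following part of [18, Theorem 1.2]. Outside a set of Hausdorff dimension zero, each supercritical energy $E$ with acceleration $\omega$ is an eigenvalue of the associated Schrödinger operator at phases $\vartheta_1,\ldots,\vartheta_{2\omega}$ that satisfy
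$$\|\vartheta_i-\vartheta_j-k\alpha\|\ge C^{-1}(1+|k|)^{-C},\qquad i\ne j,\quad k\in\mathbb Z.\tag{6.1}$$
Let $a$ be a multiplier at such an energy. By Lemma 4.1, each $\vartheta_i$ is at negligible distance from a point $c_j+k\alpha$ with $|k|\le n$. By (6.1), different indices $i$ require different indices $j$. So every $c_j$ is at negligible distance from the set $\{\vartheta_i+k\alpha:1\le i\le2\omega,\ |k|\le n\}$.

The argument for (5.1) applies to this set. It shows that the points $c_j$ lie on the orbits of the phases $\vartheta_i$, one on each orbit. By (6.1), $a$ is nonresonant. **QED**
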